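\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Galois images of crystalline lattices]{Galois images of crystalline lattices and integral parabolicity in the imperfect residue field case}
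\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y \to X$ be a smooth projective family over a number field, and let $L$ be the completion of the function field of $X$ at the generic point of its reduction at a place above $p$. The $p$-adic cohomology of the family is a lattice in a crystalline representation of $\Gal(\overline{L}/L)$. For all but finitely many places, we determine the image of this representation exactly. It is the stabilizer, in the global monodromy group, of a parabolic subgroup whose type is given by the Hodge cocharacter. This is an integral, mixed characteristic form of Crew's parabolicity conjecture, and it extends theorems of Igusa and Katz--Mazur from modular curves to arbitrary families. For example, an abelian scheme with Zariski dense monodromy in $\mathrm{Sp}_{2g}$ is generically ordinary at almost every place, with $p$-adic monodromy group $\GL_g(\Z_p)$ on the ordinary locus.
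\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{sec:intro}

Let $F$ be a number field, let $X$ be a smooth geometrically connected variety over $F$, and let $f\colon Y \to X$ be smooth and projective. Fix an integer $i \geq 0$ and a model of $f$ over a localization of $\cO_F$. At all but finitely many places $v$, the model is smooth and the special fiber of $X$ is geometrically irreducible. Let $p$ be the residue characteristic of such a place, and let $L$ be the completion of $F(X)$ at the generic point of the special fiber. Then $L$ is a complete discrete valuation field whose residue field has a finite $p$-basis, and
\[
V_p \coloneqq H^i_{\text{\'et}}(Y_{\overline{L}}, \Z_p)/\mathrm{tors}
\]
is a lattice in a crystalline representation of $\Gal_L \coloneqq \Gal(\overline{L}/L)$.

In small weights, such lattices are classified by strongly divisible lattices, and the one attached to $V_p$ is computed by crystalline cohomology \cite{Moon}. Restriction to $\Gal_L$ has become a basic tool for studying crystalline and semistable local systems (cf.~\cite{DLMS}, \cite{DW}). These results describe the lattice, but they do not say how much of the monodromy of the family is seen by $\Gal_L$. We answer this question for almost all $v$.

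Write $\rho$ for the action of $\pi_1(X_{F_v})$ on $V_p$. Let $\Pi$ be its image, and let $\Pi^{\mathrm{geo}} \subset \Pi$ be the image of the geometric fundamental group. Let $G \subset \GL(V_p)$ be the schematic closure of the identity component of the algebraic monodromy group of $\Pi^{\mathrm{geo}}$. For large $p$ it is a semisimple group over $\Z_p$, so Frobenius $\sigma$ acts on its set $\Delta$ of simple roots. Through the $p$-adic comparison isomorphism, the Hodge filtration gives a conjugacy class of cocharacters of $G^{\ad}$. Let $\mu$ be its antidominant member, and set
\[
J_\mu \coloneqq \{\alpha \in \Delta \mid \langle \alpha, \mu\rangle \neq 0\}, \qquad J \coloneqq \bigcup_{j} \sigma^j (J_\mu).
\]
A parabolic subgroup has \textit{type} $J$ if it is conjugate to the standard one whose Levi factor has simple roots $\Delta \setminus J$.

\begin{thm}[Theorem \ref{thm:final}] \label{thm:main}
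For all but finitely many $v$, there is a parabolic subgroup $P \subset G$ of type $J$ such that
\begin{align*}
\rho(\Gal_L) &= \{\gamma \in \Pi \mid \gamma P \gamma^{-1} = P\},\\
\rho(\Gal_{L\overline{F}_v}) &= \{\gamma \in \Pi^{\mathrm{geo}} \mid \gamma P \gamma^{-1} = P\}.
\end{align*}
Both groups contain the image of $\widetilde{P}(\Z_p)$, where $\widetilde{P}$ is the preimage of $P$ in the simply connected cover of $G$.
\end{thm}

There is no hypothesis on the monodromy, the Hodge numbers or the Newton polygon of the family. The conclusion is an equality of compact groups, and not only of their Zariski closures. We give two applications. The first concerns the special fiber alone.

\begin{cor}[Corollary \ref{cor:igusa}] \label{cor:intro-igusa}
Suppose $V_p = V' \oplus V_p^G$, where $G = \mathrm{Sp}(V')$, or $G = \mathrm{SO}(V')$ and the middle Hodge number of $V'$ is at least $2$. Let $h^j$ be the Hodge numbers of $V'$. For all but finitely many $v$, the $F$-crystal attached to $V'$ is generically ordinary, and its parts of slope $j < i/2$ have joint geometric monodromy group $\prod_{j < i/2} \GL_{h^j}(\Z_p)$.
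\end{cor}

This applies to every abelian scheme with Zariski dense monodromy in $\mathrm{Sp}_{2g}$, and to every Lefschetz pencil of hypersurfaces with infinite monodromy. The second application generalizes the fact that the components in characteristic $p$ of the modular curve of level $p^n$ are indexed by $\mathbf{P}^1(\Z/p^n)$ \cite[Ch.~13]{KM}.

\begin{cor}[Corollary \ref{cor:components}] \label{cor:intro-components}
Suppose the geometric algebraic monodromy group is connected. For all but finitely many $v$ and all $n \geq 1$, consider the connected cover of $X_{\overline{F}_v}$ cut out by $V_p/p^n$. The irreducible components of the special fiber of its normalized model are in bijection with $(G/P)(\Z/p^n)$.
\end{cor}

The surjectivity in Corollary \ref{cor:intro-igusa} goes back to Igusa \cite{Igusa68} for modular curves. It has been proved for various Shimura varieties and moduli of curves (cf.~\cite{Ribet}, \cite[Ch.~V.7]{FC}, \cite{Ekedahl}, \cite{Hida}, \cite{vHX}), using boundary points, deformation theory or Hecke correspondences. These tools are not available for a general family. The general result in the subject is Crew's parabolicity conjecture \cite{Crew}, proved by D'Addezio \cite{DAddezio} using work of de Jong \cite{deJong} and Tsuzuki \cite{Tsuzuki}; see also \cite{DAddezio2}. It holds for every $p$, and determines the algebraic monodromy group of an $F$-isocrystal in terms of its slope filtration. It does not give the image on a lattice, even modulo $p$. To our knowledge, Theorem \ref{thm:main} is the first integral result for arbitrary families. Finitely many places have to be excluded (Remark \ref{rem:exceptions}), and we do not make this set explicit.

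The proof does not use \cite{DAddezio}. Its main point is that the Gauss--Manin connection is independent of $p$, whereas Frobenius modulo $p$ has poles of order $O(p)$. Comparing degrees shows that Galois-stable subspaces modulo $p$ are $P$-stable (Theorem \ref{thm:subspaces}). This step is modelled on the $\dagger$-hulls of \cite{Tsuzuki} and \cite{DAddezio}, with subbundles of bounded degree in place of overconvergent subobjects. With Nori's theorem \cite{Nori}, it accounts for the derived group of $P$. The torus quotient of $P$ needs different arguments. We use an auxiliary function in the manner of Stepanov \cite{Stepanov} to produce simple zeros of the partial Hasse invariants, extending Igusa's use of a differential equation in \cite{Igusa58}. We then compute the local monodromy at these zeros modulo $p^2$. Finally, we reduce to curves by perfecting part of the residue field, as in \cite{Moon}.

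Section \ref{sec:prelim} sets up the crystalline lattices attached to a family over a curve. Section \ref{sec:horizontal} contains the estimates for horizontal lines modulo $p$. We construct $P$ and study Galois-stable subspaces in Section \ref{sec:parabolic}, and treat the torus quotient in Section \ref{sec:torus}. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:image}.

\section{Crystalline lattices attached to a family over a curve} \label{sec:prelim}

\subsection{Frames} \label{sec:frames}

Until Section \ref{sec:general}, $X$ is a smooth connected affine curve over $\C$ with smooth compactification $\overline{X}$, and $f\colon Y \to X$ is smooth and projective. Let $V$ be the $i$-th integral cohomology of a fiber modulo torsion, let $\Gamma \subset \GL(V)$ be the monodromy group, and let $G$ be the identity component of its Zariski closure. It is semisimple by \cite[Cor.~4.2.9]{Deligne}. Write $\mathfrak{g}$ for its Lie algebra and $\widetilde{G}$ for its simply connected cover. Let $G_1$ be the identity component of the normalizer of $G$ in $\GL(V)$. This is a reductive group mapping onto $G^{\ad}$. Let $E = H^i_{\mathrm{dR}}(Y/X)$.

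\begin{lem} \label{lem:frame}
After replacing $X$ by a connected finite \'etale Galois cover of a dense open subset, the following hold.
\begin{enumerate}
\item $\Gamma$ lies in the image of $\widetilde{G}(\Q)$, and $X$ has an \'etale coordinate $z$. Put $\partial = d/dz$.
\item $f$ extends to a proper log smooth morphism over $\overline{X}$ with reduced fibers.
\item There is an isomorphism $E \cong V \otimes \cO_X$, called a \emph{frame}, in which the connection is $\nabla = \partial + \omega$ with $\omega \in \mathfrak{g} \otimes \cO(X)$, and $\Fil^j E$ is the sum of the spaces of weight $\geq j$ for a cocharacter $\mu$ of $G_{1, \C}$.
\item For each representation $T$ of $\widetilde{G}_{\C}$, the $\nabla$-stable subspaces of $T \otimes \C(X)$ are the spaces $T' \otimes \C(X)$ with $T' \subset T$ a subrepresentation.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that $\Gamma$ is finitely generated and the cokernel of $\widetilde{G}(\Q) \to G(\Q)$ is abelian of finite exponent. Part (2) follows from semistable reduction \cite{KKMS}. All four conditions are preserved by further covers.

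Since $E$ is regular singular, it comes from a $G$-torsor with connection whose differential Galois group is $G$. By the theorem of the fixed part, the $G$-invariant tensors form constant Hodge substructures. So the Hodge cocharacters of the fibers normalize $G$ and have constant image in $G_1/G$. By continuity, they lie in one $G(\C)$-conjugacy class, say that of $\mu$. The sections of the torsor which carry the Hodge filtration to the filtration of $\mu$ then form a torsor under a parabolic subgroup of $G$. It has a section on a cover, which proves (3). As $\omega$ has values in $\mathfrak{g}$, the differential Galois group of $\partial + \omega$ on a faithful representation of $\widetilde{G}$ is a subgroup of $\widetilde{G}$ \cite[Prop.~1.31]{vdPS}. It maps onto $G$, so it equals $\widetilde{G}$. This gives (4).
\end{proof}

Multiplying a frame by an element of the normalizer of $G$ in $\GL(V_{\C})$ gives another frame. We fix finitely many frames in this way, one for each component of the normalizer.

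Spread out all these data over a finitely generated ring $A \subset \C$ over which $G$ splits. By a \textit{point} we mean a homomorphism $A \to \cO_K = W(k)$, where $k$ is algebraically closed of characteristic $p$. Given a point, let $R$ be the $p$-adic completion of $\cO(X_{\cO_K})$, let $\cO_L$ be the completion of $R_{(p)}$, and let $\kappa = k(X)$ be its residue field. We identify the \'etale cohomology of $Y_{\overline{L}}$ with $V_p = V \otimes \Z_p$, so that the geometric monodromy group is the closure of $\Gamma$.

\medskip
\noindent\textbf{Convention.} Until Section \ref{sec:general}, every statement is asserted for all points, after $A$ has been suitably enlarged. In particular $p$ is large. The letter $c$ denotes positive constants independent of the point. If a statement involves an auxiliary object in characteristic $0$, such as a representation or a bound, then $A$ and $c$ may depend on it. Only finitely many such objects are needed. The representations which occur are assumed to be semisimple modulo $p$, with the same decomposition as in characteristic $0$.

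\subsection{Fontaine--Laffaille modules}

Choose $a \in \cO_K$, put $t = z - a$, and let $\sigma$ be the Frobenius lift on $R$ with $\sigma(t) = t^p$. Let $R'$ be the $p$-adic completion of an \'etale $R$-algebra with connected special fiber. A \textit{Fontaine--Laffaille module} over $R'$ is a finite projective module $M$ with a filtration by direct summands, a connection satisfying Griffiths transversality, and a horizontal $\sigma$-linear map $\varphi$ on $M[p^{-1}]$ such that $\sum_j p^{-j}\varphi(\Fil^j M)$ generates $M$. We use covariant functors.

\begin{thm}[cf.~{\cite[Thm.~2.6, 6.2]{Faltings}}, \cite{Tsuji}] \label{thm:FL}
Consider modules whose weights lie in an interval of length at most $p-2$.
\begin{enumerate}
\item There is an exact functor $T_{\cris}$ to lattices in crystalline representations of $\pi_1(R'[p^{-1}])$, with $D_{\cris}(T_{\cris}(M)[p^{-1}]) = M[p^{-1}]$. It respects duals and tensor products in this range.
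\item Subrepresentations of $T_{\cris}(M)/p$ correspond bijectively to subobjects of $M/p$.
\item For a smooth projective $R'$-scheme whose dimension is small compared with $p$ and whose Hodge cohomology is locally free, de Rham cohomology is a Fontaine--Laffaille module, and $T_{\cris}$ carries it to \'etale cohomology. This is compatible with pullbacks and cup products. Modulo $p$, the divided Frobenii split the conjugate filtration and induce the inverse Cartier isomorphism.
\end{enumerate}
\end{thm}

The group $\Gal_L$ is the limit of the groups $\pi_1(R'[p^{-1}])$ over the dense affine open subsets of $\mathrm{Spf}\, R$. So (2) also holds for $\Gal_L$ and $M \otimes \kappa$. Over $\cO_L$, the identification in (3) is also a special case of \cite[Thm.~1.2]{Moon}.

Let $\mathbf{OB}_{\cris}$ be the crystalline period ring of $L$ \cite{Brinon}, which is a domain. In a frame, the comparison isomorphism from \'etale to de Rham cohomology is a matrix $y \in \GL(V)(\mathbf{OB}_{\cris})$.

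\begin{lem} \label{lem:G-structure}
For one of the fixed frames, $y \in G_1(\mathbf{OB}_{\cris})$. We have $\rho(\Gal_L) \subset G_1(\Z_p)$, and in this frame
\[
\varphi = g \circ \sigma \circ \mu(p) \quad \text{on } V_p \otimes_{\Z_p} R, \qquad \text{with } g \in G_1(R).
\]
\end{lem}

\begin{proof}
The group $G$ is the pointwise stabilizer of the spaces $(V^{\otimes n})^G$ for finitely many $n$. Let $Z_n$ be a smooth projective compactification of the $n$-th fiber power of $Y$ over $X$, spread out over $A$. By \cite[Thm.~4.1.1]{Deligne}, $(V^{\otimes n})^G$ is the image of the cohomology of $Z_n$, both in \'etale and in de Rham cohomology. By functoriality, $y$ preserves these spaces, so it normalizes $G$. It lies in a single component of the normalizer, and we choose the frame accordingly. Now $\rho(\gamma) = y^{-1}\gamma(y)$, and the matrix of $\varphi$ is $y\varphi(y)^{-1}$. Both lie in $G_1$. Finally, $g$ is invertible over $R$ by the definition of a Fontaine--Laffaille module.
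\end{proof}

We use this frame from now on. For a representation $T$ of $G^{\ad}_{\Q_p}$, the matrix $y$ identifies $D_{\cris}(T)$ with $T \otimes L$. If $T$ is a fixed representation over $\Q$, then $T_{\Z_p}$ is a $G_1$-equivariant direct summand of a sum of tensor powers of $\mathrm{End}(V_p)$. Hence $T_{\Z_p} = T_{\cris}(T_{\Z_p} \otimes R)$, compatibly with all $G$-equivariant endomorphisms.

\subsection{Divided Frobenius}

Choose a maximal torus and a Borel subgroup of $\widetilde{G}_A$ for which the image of $\mu$ in $G^{\ad}$ is antidominant. Define $\Delta$, $J_\mu$ and $J$ as in Section \ref{sec:intro}. For a dominant weight $\lambda$, let $V_\lambda$ be the irreducible representation with highest weight vector $e_\lambda$, and let $\ell_\lambda$ be the linear form giving the coefficient of $e_\lambda$. For the fundamental weight $\varpi_\alpha$ we write $V_\alpha$, $e_\alpha$, $\ell_\alpha$. We say $\lambda$ is \textit{supported on} $J$ if it is a combination of the $\varpi_\alpha$ with $\alpha \in J$.

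Grade $V_\lambda = V_\lambda^0 \oplus V_\lambda^1 \oplus \cdots$ by $\mu$, shifted so that $e_\lambda$ has degree $0$. Let $\pr$ be the projection to $V_\lambda^0$. We have $V_\alpha^0 = \langle e_\alpha \rangle$ exactly when $\alpha \in J_\mu$. Since $\widetilde{G}_{\Z_p}$ is quasi-split, the sum of the $V_\lambda$ over a $\sigma$-orbit descends from $\cO_K$ to $\Z_p$. This gives semilinear maps $\sigma\colon V_\lambda \to V_{\sigma\lambda}$.

The image of $g$ in $G^{\ad}(R)$ lifts to $\tilde{g} \in \widetilde{G}(R')$ for some connected finite \'etale $R$-algebra $R'$. Define
\[
\phi\colon V_\lambda \otimes R' \to V_{\sigma\lambda} \otimes R', \qquad \phi\Big(\sum_j v_j\Big) = \tilde{g}\,\sigma\Big(\sum_j p^j v_j\Big) \quad (v_j \in V^j_\lambda \otimes R').
\]
If $\lambda$ is in the root lattice, then $\phi$ is defined over $R$. Horizontality of $\varphi$ is an identity in the Lie algebra of $G_1$. Projecting it to $\mathfrak{g}$ gives the first of the formulas
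\begin{equation} \label{eq:phi}
\nabla \circ \phi = p t^{p-1} \phi \circ \nabla, \qquad \phi \equiv \tilde{g} \circ \sigma \circ \pr \pmod{p}.
\end{equation}
In particular, every vector $\phi(v)$ is horizontal modulo $p$.

\begin{lem} \label{lem:rank-one}
Let $\lambda$ be supported on $J$, and let $r$ be the order of $\sigma$ on $\Delta$. Then the linearization of $\phi^r$ on $V_\lambda$ has rank at most $1$ modulo $p$. Thus the iterates of $\bigwedge^2 \phi$ tend to $0$.
\end{lem}

\begin{proof}
For an antidominant cocharacter $\nu$, let $\pr_\nu$ be the corresponding projection to degree $0$. Let $\nu'$ be another such cocharacter, and let $h = u^- \tau u$ be in the big cell. We have $u \pr_{\nu'} = \pr_{\nu'} u_0$ and $\pr_\nu u^- = u_0^- \pr_\nu$, where $u_0$ and $u_0^-$ are the components of $u$ and $u^-$ in the centralizers of $\nu'$ and $\nu$. Also $\pr_\nu \pr_{\nu'} = \pr_{\nu + \nu'}$. By density of the big cell, the Zariski closures satisfy
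\[
\overline{\widetilde{G} \pr_\nu \widetilde{G}} \cdot \overline{\widetilde{G} \pr_{\nu'} \widetilde{G}} \subset \overline{\widetilde{G} \pr_{\nu + \nu'} \widetilde{G}}.
\]
By (\ref{eq:phi}), the linearization of $\phi^r$ modulo $p$ therefore lies in $\overline{\widetilde{G} \pr_{\nu} \widetilde{G}}$, where $\nu$ is the sum of the antidominant conjugates of $\sigma\mu, \ldots, \sigma^r\mu$. This $\nu$ is nonzero on every root in $J$, so $\pr_\nu$ has rank $1$ on $V_\lambda$.
\end{proof}

The \textit{degree} of an element of $\kappa$ is the degree of its polar divisor on $\overline{X}_k$.

\begin{lem} \label{lem:degree}
Let $\lambda$ be in the root lattice. The matrix entries of $\phi\colon V_\lambda \otimes \kappa \to V_{\sigma\lambda} \otimes \kappa$ have degree at most $cp$.
\end{lem}

\begin{proof}
The entries are regular on $X_k$. Let $x \in \overline{X}_k \setminus X_k$, and let $\overline{E}$ be the log de Rham cohomology of the model in Lemma \ref{lem:frame}(2). In characteristic $0$, and hence over $A$, the log Hodge sheaves are locally free and the Hodge spectral sequence degenerates. By the log Cartier isomorphism, $\overline{E}_k$ has a conjugate filtration by subbundles, whose graded pieces are the Frobenius pullbacks of the Hodge graded pieces (cf.~\cite[Thm.~4.12]{Kato}, \cite{Illusie}).

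Splitting this filtration near $x$ gives an isomorphism $g_x\colon \sigma^* \mathrm{gr}\,\overline{E}_k \to \overline{E}_k$ near $x$. Our frame and its inverse have poles of order at most $c$ with respect to $\overline{E}$. So in the frame, $g_x^{\pm 1}$ have poles of order at most $cp$ at $x$. By Theorem \ref{thm:FL}(3), $g^{-1}g_x - 1$ strictly lowers the grading by $\sigma\mu$.

Realize $V_\lambda$ as a direct summand of $\mathrm{End}(V)^{\otimes n}$, and let $\varepsilon$ be a constant $G_1$-equivariant projector onto $\sigma(V_\lambda)$. If $v \in V^0_\lambda$, then $\sigma(v)$ has the lowest degree occurring in $\sigma(V_\lambda)$. Thus $\varepsilon g^{-1} g_x \sigma(v) = \sigma(v)$, that is, $\phi(v) = \varepsilon g_x \sigma(v)$. This bounds the pole at $x$.
\end{proof}

\section{Horizontal lines modulo $p$} \label{sec:horizontal}

The \textit{height} $\hgt(S)$ of a subspace $S \subset \kappa^n$ is the degree of the corresponding map from $\overline{X}_k$ to the Grassmannian, in its Pl\"ucker embedding. The reduced echelon bases of $S$ and of its annihilator have entries of degree at most $\hgt(S)$. Conversely, a space cut out by at most $c$ linear forms with coefficients of degree at most $B$ has height at most $cB$. We also have $\deg(\partial a) \leq 2\deg(a) + c$. This gives the following estimates.
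\begin{itemize}
\item[(H1)] If $h$ is a matrix with entries of degree at most $cp$, then $\hgt(h^{-1}S) \leq c(\hgt(S) + p)$.
\item[(H2)] The largest subspace of $S$ stable under $\partial$, or under $\nabla$, has height at most $c(\hgt(S) + 1)$. Indeed, it is cut out by the equations of $S$ and their derivatives of order less than $n$.
\item[(H3)] The span $\sigma^* S$ of $\sigma(S)$ has height $p \hgt(S)$.
\end{itemize}

\begin{lem} \label{lem:hull}
Fix a representation $T$ of $\widetilde{G}$ and a bound $B$. If $S \subset T \otimes \kappa$ has height at most $B$, then the largest $\nabla$-stable subspace of $S$ is $T' \otimes \kappa$ for a subrepresentation $T' \subset T_k$.
\end{lem}

\begin{proof}
By (H2) we may assume that $S$ is $\nabla$-stable. By Riemann--Roch, $S$ is spanned by vectors which are regular on $X_k$ and have poles of bounded order at the boundary. For such spaces, the assertion is a first order statement about the algebraically closed field $k$ with parameters in $A$. It holds for $\C$ by Lemma \ref{lem:frame}(4). By elimination of quantifiers, it holds for all $k$ after inverting one element of $A$.
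\end{proof}

For $x \in \overline{X}(k)$, let $\kappa_x$ be the completion of $\kappa$ at $x$. The order $\ord_x$ of a vector is the least order of its coordinates.

\begin{lem} \label{lem:multiplicity}
Fix $\lambda$ and a nonzero linear form $\ell$ on $V_\lambda \otimes \C(X)$. If $x \in \overline{X}(k)$ and $v \in V_\lambda \otimes \kappa_x$ spans a $\nabla$-stable line, then
\[
\ord_x \ell(v) \leq \ord_x(v) + c.
\]
In particular $\ell(v) \neq 0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:frame}(4), the forms $\nabla^j \ell$ with $j < \dim V_\lambda$ are a basis of the dual of $V_\lambda \otimes \C(X)$. So the coordinates of $v$ are combinations of the values $(\nabla^j \ell)(v)$, with coefficients whose poles have order at most $c$. Assume $\ord_x(v) = 0$, and write $\nabla v = \eta v$. Then $\ord_x(\eta) \geq -c$, and
\begin{equation} \label{eq:derivative}
(\nabla^{j+1} \ell)(v) = (\partial - \eta)\big((\nabla^j \ell)(v)\big).
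\end{equation}
Hence each coordinate of $v$ has order at least $\ord_x \ell(v) - c$.
\end{proof}

\begin{cor} \label{cor:non-nilpotent}
Fix $\lambda$ in the root lattice. If $v \in V_\lambda \otimes \kappa$ and $\pr(v) \neq 0$, then $\pr(\phi^m v) \neq 0$ for all $m \geq 0$.
\end{cor}

\begin{proof}
By (\ref{eq:phi}), $\phi(v)$ is nonzero and horizontal. Apply Lemma \ref{lem:multiplicity} to $\ell_{\sigma\lambda}$, and iterate.
\end{proof}

For a nonempty subset $I \subset \Delta$, put $\lambda_I = \sum_{\alpha \in I} \varpi_\alpha$, and let $\cF_I \subset \mathbf{P}(V_{\lambda_I})$ be the orbit of the highest weight line. We call $s \in \cF_I(\kappa)$ \textit{horizontal} if the line $s$ is $\nabla$-stable. Such a point rarely meets a subvariety of codimension $2$.

\begin{prop} \label{prop:stepanov}
Fix $\epsilon > 0$ and a closed subscheme $Z \subset X \times \cF_I$ over $A$ whose fiber over $\C(X)$ has codimension at least $2$ in $\cF_I$. For every horizontal $s \in \cF_I(\kappa)$,
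\[
\#\{x \in X(k) \mid (x, s(x)) \in Z\} \leq \epsilon \hgt(s) + c.
\]
\end{prop}

\begin{proof}
Let $d = \dim \cF_I$. The space $\mathcal{R}_n = H^0(\cF_I, \cO(n)) \otimes \C(X)$ is dual to $V_{n\lambda_I} \otimes \C(X)$, and its dimension grows like $n^d$. The subspace $\mathcal{I}_n$ of sections vanishing on $Z$ has codimension $O(n^{d-2})$. Consider the conditions
\[
\Phi \in \mathcal{I}_n, \quad \nabla\Phi \in \mathcal{I}_n, \quad \ldots, \quad \nabla^{m-1}\Phi \in \mathcal{I}_n.
\]
Each is $\C(X)$-linear on the solutions of the preceding ones. So for large $n$ there is a nonzero solution $\Phi \in \mathcal{R}_n$ with $m > n/\epsilon$. Fix $n$, $m$ and $\Phi$, and assume $p > m$.

By Lemma \ref{lem:multiplicity}, $\Phi(s)$ is a nonzero rational section of $s^*\cO(n)$. It has at most $n\hgt(s) + c$ zeros, counted with multiplicity. Away from at most $c$ points of $X_k$, the $\nabla^j\Phi$ with $j < m$ are regular and vanish on $Z_k$. At a remaining point $x$ with $(x, s(x)) \in Z$, formula (\ref{eq:derivative}) shows that $\Phi(s)$ vanishes to order at least $m$. The bound follows.
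\end{proof}

\section{The parabolic subgroup and Galois-stable subspaces} \label{sec:parabolic}

\subsection{Construction of $P$}

Let $\lambda_0$ be a fixed positive multiple of $\sum_{\alpha \in J}\varpi_\alpha$ lying in the root lattice. It is $\sigma$-invariant, so $V_{\lambda_0}$ is defined over $\Z_p$. Let $\cF_J \subset \mathbf{P}(V_{\lambda_0})$ be the closed orbit, which is a point if $J$ is empty.

\begin{prop} \label{prop:P}
There is a parabolic subgroup $P \subset G_{\Z_p}$ of type $J$ normalized by $\rho(\Gal_L)$. The matrix $y$ carries the corresponding point of $\cF_J(\Z_p)$ to a point $s \in \cF_J(\cO_L)$, which is horizontal and fixed by $\varphi$.
\end{prop}

\begin{proof}
Let $v_m = \phi^m(e_{\lambda_0}) \in V_{\lambda_0} \otimes \cO_L$. By Corollary \ref{cor:non-nilpotent}, $\pr(v_m)$ is nonzero modulo $p$. By Lemma \ref{lem:rank-one}, $v_m \wedge v_{m+1} \to 0$. The lines spanned by the $v_m$ lie in $\cF_J(\cO_L)$, so they converge to a line $N$ in $\cF_J(\cO_L)$. Then $\pr(N)$ is nonzero modulo $p$, and $\phi(N)$ generates $N$. Since $\nabla v_m \equiv 0 \pmod{p^m}$ by (\ref{eq:phi}), $N$ is $\nabla$-stable.

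Thus $N[p^{-1}]$ is a subobject of $D_{\cris}(V_{\lambda_0})$, whose slope and Hodge weight both equal $\langle \lambda_0, \mu\rangle$. It is weakly admissible, so by \cite[Cor.~4.37]{Brinon} it comes from a $\Gal_L$-stable $\Q_p$-line in $V_{\lambda_0}$. As $y$ carries this line to $N$, it lies in $\cF_J(\Q_p) = \cF_J(\Z_p)$. Let $P$ be its stabilizer.
\end{proof}

The line $N$ is the part of smallest slope, so $P$ and $s$ do not depend on the coordinate $t$.

\subsection{Subspaces modulo $p$}

\begin{thm} \label{thm:subspaces}
Fix a representation $T$ of $G^{\ad}$ over $\Q$. Every $\Gal_L$-stable subspace of $T_{\F_p}$ is stable under the algebraic group $P_{\F_p}$.
\end{thm}

\begin{proof}
Passing to exterior powers, we only need to treat lines. By Theorem \ref{thm:FL}(2), a stable line corresponds to a $\nabla$-stable line $N \subset T \otimes \kappa$ with the following property. For some $a$ we have $N \subset \Fil^a$, the component $N^0$ of $N$ of weight $a$ is nonzero, and $g\sigma(N^0)$ spans $N$. Let $T' \subset T_k$ be the smallest subrepresentation such that $N \subset T' \otimes \kappa$.

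\medskip
\textit{Step 1: $T'$ is $\sigma$-stable, and all its irreducible summands have lowest $\mu$-weight $a$.}
Lemma \ref{lem:hull} applied to $\Fil^a$ gives $T' \subset \Fil^a$. Let $T'' \subset T'$ be the sum of the irreducible summands with lowest weight $a$. Then $N^0 \subset T'' \otimes \kappa$, so $N \subset \sigma(T'') \otimes \kappa$. By minimality $T' \subset \sigma(T'')$, and comparing dimensions proves the claim.

We therefore have $\phi = g \circ \sigma \circ \pr$ on $T' \otimes \kappa$, where $\pr$ is the projection to the part $T'^0$ of weight $a$.

\medskip
\textit{Step 2: $\phi^m(T' \otimes \kappa) \subset N$ for large $m$.}
Since $\pr \phi(N^0) \subset N^0$, the set
\[
S \coloneqq \{v \in T'^0 \otimes \kappa \mid (\pr \circ\, \phi)^m(v) \in N^0 \text{ for some } m\}
\]
is a $\kappa$-subspace, and $v \in S$ if and only if $\pr \phi(v) \in S$. In a $k$-basis of $T'^0$, write $\pr \circ\, \phi = h \circ \sigma$, where $\sigma$ now raises coordinates to the $p$-th power. By Lemma \ref{lem:degree}, the entries of $h$ have degree at most $cp$.

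The set $\sigma(S)$ consists of the vectors in $h^{-1}S$ with coordinates in $\kappa^p$. A subspace is $\partial$-stable exactly when it is spanned by vectors with coordinates in $\kappa^p$, as one sees from its reduced echelon basis. So $\sigma^* S$ is the largest $\partial$-stable subspace of $h^{-1}S$. By (H1)--(H3),
\[
p \hgt(S) \leq c\,(\hgt(S) + p).
\]
For $p \geq 2c$ this gives $\hgt(S) \leq 2c$, a bound independent of $p$. We can now apply Lemma \ref{lem:hull} to $S \oplus (\Fil^{a+1}T' \otimes \kappa)$, which contains $N$. By minimality of $T'$, we get $S = T'^0 \otimes \kappa$. The claim follows.

\medskip
\textit{Step 3: $T' \cong V_\lambda$ with $\lambda$ supported on $J$.}
Let $V_\lambda \subset T'$ be an irreducible summand. By Corollary \ref{cor:non-nilpotent} and Step 2, the vector $\phi^m(e_\lambda) \in \sigma^m(V_\lambda) \otimes \kappa$ spans $N$ for large $m$. Hence $T' = \sigma^m(V_\lambda)$. So $T' = V_\lambda$ is irreducible, and $\sigma\lambda = \lambda$.

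Suppose $\langle \lambda, \alpha^\vee\rangle > 0$ for some $\alpha \notin J$. Let $f_\alpha$ be the lowering operator. Then $w = e_\lambda \wedge f_\alpha e_\lambda$ is a highest weight vector, generating a copy of $V_{2\lambda - \alpha}$ in $\bigwedge^2 T'$. Since $\langle \sigma^j\alpha, \mu\rangle = 0$ for all $j$, every $\sigma$-conjugate of this copy has lowest $\mu$-weight $2a$. So $\bigwedge^2 \phi$ restricts to the divided Frobenius on these conjugates. By Corollary \ref{cor:non-nilpotent}, $(\bigwedge^2\phi)^m(w) \neq 0$ for all $m$. This contradicts Step 2.

\medskip
\textit{Step 4: conclusion.}
Being $\sigma$-stable, $T'$ is defined over $\F_p$. It is the image of a $G$-equivariant idempotent, which lifts to $\Z_p$. So $T'_{\F_p}$ corresponds to the subobject $T' \otimes \kappa$. By Step 3, $T'_{\F_p}$ contains a $P$-stable line, which is $\Gal_L$-stable by Proposition \ref{prop:P}. Let $N' \subset T' \otimes \kappa$ be the corresponding subobject. Since $T'$ is irreducible, Steps 1 and 2 apply to $N'$ with the same $T'$. Hence $N$ and $N'$ are both spanned by $\phi^m(e_\lambda)$, and the given line is $P$-stable.
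\end{proof}

\section{Hasse invariants and the torus quotient} \label{sec:torus}

Let $\widetilde{P} \subset \widetilde{G}_{\Z_p}$ be the preimage of $P$, and let $\mathbb{S}$ be its maximal torus quotient. The characters $\varpi_\alpha$ with $\alpha \in J$ form a basis of the character group of $\mathbb{S}$. So
\[
\mathbb{S}(\Z_p) \cong \prod_O W(\F_{p^{|O|}})^\times,
\]
where $O$ runs over the $\sigma$-orbits in $J$. By Lemma \ref{lem:frame}(1) and Proposition \ref{prop:P}, $\rho(\Gal_{L\overline{K}})$ lies in the image of $\widetilde{P}(\Z_p)$. Let $H \subset \widetilde{P}(\Z_p)$ be its full preimage. In this section we show that $H$ maps onto $\mathbb{S}(\Z_p)$.

\subsection{Simple zeros}

For $\alpha \in J$, the point $s$ defines a $\nabla$-stable line $N_\alpha \subset V_\alpha \otimes \cO_L$. Let $\overline{N}_\alpha$ be its reduction. By Lemma \ref{lem:multiplicity}, $\pr(\overline{N}_\alpha) \neq 0$. Since $s$ is fixed by $\varphi$, it follows that $\phi(N_\alpha)$ generates $N_{\sigma\alpha}$. For $x \in \overline{X}(k)$ and a generator $v$ of $\overline{N}_\alpha$, put
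\[
o_\alpha(x) \coloneqq \ord_x \pr(v) - \ord_x(v).
\]
For $\alpha \in J_\mu$, this is the order of vanishing at $x$ of a partial Hasse invariant.

\begin{prop} \label{prop:simple-zero}
Let $I \subset J$ be nonempty and $\sigma$-stable. There exist $\alpha \in I \cap J_\mu$ and $x \in X(k)$ such that $o_\alpha(x) = 1$, and $o_\beta(x) = 0$ for all $\beta \in I \setminus \{\alpha\}$.
\end{prop}

\begin{proof}
Put $h_\beta = \hgt(\overline{N}_\beta)$, and choose $\alpha \in I$ with $h_\alpha$ maximal. A $\nabla$-stable line of bounded height would be a subrepresentation, by Lemma \ref{lem:hull}. So we may assume that $h_\alpha$ exceeds any prescribed constant.

The line $\sigma^*\pr(\overline{N}_\alpha)$ is the preimage of $\overline{N}_{\sigma\alpha}$ under the linearization of $\phi|_{V_\alpha^0}$, which is injective. Apply Lemma \ref{lem:degree}, (H1) and (H3) to a fixed multiple of $\varpi_\alpha$ in the root lattice. We obtain
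\[
p\Big(h_\alpha - \sum_{x \in \overline{X}(k)} o_\alpha(x)\Big) = p \hgt(\pr \overline{N}_\alpha) \leq c\,(h_{\sigma\alpha} + p) \leq c\,(h_\alpha + p).
\]
Also $o_\alpha(x) \leq c$ for all $x$, by Lemma \ref{lem:multiplicity}. Hence there is a constant $c_0$ such that $o_\alpha(x) > 0$ for at least $h_\alpha/c_0 - c_0$ points $x \in X(k)$.

Let $Z \subset X \times \cF_I$ be the union of the following loci, for $\beta, \gamma \in I$:
\begin{itemize}
\item $\pr = 0$ on the line in $V_\beta$, where $\beta \notin J_\mu$;
\item $\ell_\beta = \ell_\gamma = 0$, where $\beta, \gamma \in J_\mu$ are distinct;
\item $\ell_\beta = \nabla\ell_\beta = 0$, where $\beta \in J_\mu$.
\end{itemize}
The $\varpi_\beta$ freely generate the monoid of effective divisor classes on $\cF_I$. So each nonzero linear form on $V_\beta$ cuts out a prime divisor, and this divisor determines $\beta$ and the form up to a scalar. Now $\dim V_\beta^0 \geq 2$ for $\beta \notin J_\mu$, and $\ell_\beta$, $\nabla\ell_\beta$ are independent by Lemma \ref{lem:frame}(4). Thus $Z$ has codimension at least $2$ over $\C(X)$.

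The horizontal point of $\cF_I(\kappa)$ defined by $s$ has height at most $|I| h_\alpha$. Apply Proposition \ref{prop:stepanov} with $\epsilon = 1/(2c_0|I|)$. As $h_\alpha$ is large, there is an $x \in X(k)$ with $o_\alpha(x) > 0$ at which this point avoids $Z$. The first two kinds of loci show that $\alpha \in J_\mu$ and that the other $o_\beta(x)$ vanish. The third, with (\ref{eq:derivative}), shows that $o_\alpha(x) = 1$.
\end{proof}

\subsection{Local monodromy}

Let $I$, $\alpha$ and $x$ be as in Proposition \ref{prop:simple-zero}, and choose the coordinate $t$ to vanish at $x$. Put $R_x = \cO_K[\![t]\!]$, and extend $R \to R_x$ to $R'$. Let $\cO_{L_x}$ be the $p$-adic completion of $R_x[t^{-1}]$. Its residue field is $\kappa_x = k(\!(t)\!)$, and we write $\ord$ for $\ord_x$.

For a $\sigma$-orbit $O \subset J$, the module $N_O = \bigoplus_{\beta \in O} N_\beta \otimes \cO_{L_x}$ is a unit root crystal for $\phi$. Let $d = |O|$ and $q = p^d$. The associated Galois representation is a character
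\[
\psi_O\colon \Gal_{\kappa_x} \to W(\F_q)^\times.
\]
Explicitly, let $n$ generate one of the summands, and write $\phi^d(n) = un$. Then $\psi_O$ gives the action on the unit solutions of $\sigma^d(w)u = w$ in the completed maximal unramified extension of $\cO_{L_x}$. This character is multiplicative in $u$, and it is trivial if $u \in R_x^\times$.

\begin{prop} \label{prop:local}
Let $O \subset I$ be an orbit. If $\alpha \notin O$, then $\psi_O$ is trivial. If $\alpha \in O$, then $\psi_O$ is surjective.
\end{prop}

\begin{proof}
Suppose $\alpha \notin O$, and let $\beta \in O$. Lift a generator of $\overline{N}_\beta$ of order $0$ to $v \in V_\beta \otimes R_x$. As $o_\gamma(x) = 0$ for all $\gamma \in O$, each $\phi^{md}(v)$ is again such a lift. By Lemma \ref{lem:rank-one}, the lines they span converge to $N_\beta$. So $N_\beta$ has a generator over $R_x$ for which $u \in R_x^\times$, and $\psi_O$ is trivial.

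Now suppose $\alpha \in O$. It suffices to prove surjectivity modulo $p^2$. Normalize the generator of $N_\alpha \otimes \cO_{L_x}$ as
\[
n = e_\alpha + v_1 + v_2 + \cdots, \qquad v_j \in V_\alpha^j \otimes \cO_{L_x}.
\]
Modulo $p$, the vector $tn$ has order $0$, and $(\nabla\ell_\alpha)(tn)$ is a unit by (\ref{eq:derivative}). By Griffiths transversality, $\nabla\ell_\alpha$ vanishes in degrees $\geq 2$. Hence $v_1$ has order $-1$ modulo $p$.

For $1 \leq j \leq d$, put $a_j = \phi^j(e_\alpha)$ and $b_j = \phi^{j-1}(\tilde{g}\sigma(v_1))$. Then
\[
\phi^j(n) \equiv a_j + p\, b_j \pmod{p^2}.
\]
The vector $a_j$ is defined over $R_x$, and by induction it reduces to a generator of $\overline{N}_{\sigma^j\alpha}$ of order $0$. So $\ell_\alpha(a_d) = t\varepsilon + p\delta$ with $\varepsilon \in R_x^\times$ and $\delta \in \cO_K$. From now on we regard $a_j$ and $b_j$ modulo $p$, and write $O(t^{-1})$ for an element of order at least $-1$. We have
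\[
u \equiv t\,\varepsilon\,(1 + p\theta) \pmod{p^2}, \qquad \theta = \frac{\ell_\alpha(b_d)}{\ell_\alpha(a_d)} + O(t^{-1}) \in \kappa_x.
\]
The factor $t$ contributes the Teichm\"uller lift of a tame character onto $\F_q^\times$. The factor $1 + p\theta$ contributes the additive character of the equation $\xi^q - \xi = -\theta$. So it remains to show that for $\zeta \in \F_q^\times$, the element $\zeta\theta$ is not of the form $\xi^p - \xi$ with $\xi \in \kappa_x$. Suppose that it is.

Let $j \geq 1$ be minimal such that $\beta \coloneqq \sigma^j\alpha$ lies in $J_\mu$, and put $\theta_j = \ell_\beta(b_j)/\ell_\beta(a_j)$. Since $V_\beta^0$ is a line, $\pr(b_j) = \theta_j \pr(a_j)$. So $\theta = \theta_j^{p^{d-j}} + O(t^{-1})$. It follows that $\zeta'\theta_j + O(t^{-1}) = \xi^p - \xi$ for some $\zeta' \in \F_q^\times$ and $\xi \in \kappa_x$. We have $\ord(b_j) \geq -p^j$, so $\ord(\theta_j) \geq -p^j - 1$ and $\ord(\xi) \geq -p^{j-1}$. Differentiating,
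\begin{equation} \label{eq:small-pole}
\ord(\partial\theta_j) \geq -p^{j-1} - 1.
\end{equation}

We now estimate $\partial\theta_j$ using $w_l = a_l \wedge b_l$. By (\ref{eq:phi}), the $a_l$ are horizontal, and so are the $b_l$ with $l \geq 2$. Applying (\ref{eq:phi}) to $v_1$ and dividing by $p$ gives
\[
\nabla b_1 = t^{p-1}\,\ell_\alpha(\omega v_1)^p\, a_1 = O(t^{-1})\, a_1.
\]
Thus every $w_l$ is horizontal, and
\begin{equation} \label{eq:wronskian}
\partial\theta_j = \frac{(\ell_\beta \wedge \nabla\ell_\beta)(w_j)}{\ell_\beta(a_j)^2} + O(t^{-1}).
\end{equation}

For a simple root $\gamma$, let $Q_\gamma \subset \bigwedge^2 V_\gamma$ be the irreducible subrepresentation generated by $e_\gamma \wedge f_\gamma e_\gamma$. If $\gamma \in J_\mu$, then $e_\gamma \wedge V_\gamma^1 \subset Q_\gamma$. Indeed, $V^1_\gamma$ is spanned by vectors $f_{\gamma_1} \cdots f_{\gamma_m} f_\gamma e_\gamma$ with $\gamma_1, \ldots, \gamma_m \notin J_\mu$, and the corresponding operators $f_{\gamma_1}, \ldots, f_{\gamma_m}$ kill $e_\gamma$. We have
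\[
w_1 = \tilde{g}\sigma(e_\alpha \wedge v_1), \qquad w_{l+1} = \tilde{g}\sigma\big((\textstyle\bigwedge^2 \pr)(w_l)\big).
\]
So $w_l \in Q_{\sigma^l\alpha} \otimes \kappa_x$, and $\ord(w_1) = -p$.

For $1 \leq l < j$, the map $\bigwedge^2\pr$ is nonzero on $Q_{\sigma^l\alpha}$, because $\sigma^l\alpha \notin J_\mu$. Lemma \ref{lem:multiplicity} gives $\ord(w_{l+1}) \leq p(\ord(w_l) + c)$. Hence $\ord(w_j) \leq -p^j + cp^{j-1}$. The form $\nabla\ell_\beta$ vanishes in degrees $\geq 2$ and is independent of $\ell_\beta$, so it is nonzero on $V_\beta^1$. Therefore $\ell_\beta \wedge \nabla\ell_\beta$ is nonzero on $Q_\beta$. By Lemma \ref{lem:multiplicity} and (\ref{eq:wronskian}),
\[
\ord(\partial\theta_j) \leq -p^j + cp^{j-1}.
\]
For large $p$ this contradicts (\ref{eq:small-pole}).
\end{proof}

\subsection{Surjectivity onto the torus}

\begin{prop} \label{prop:torus}
The map $H \to \mathbb{S}(\Z_p)$ is surjective.
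\end{prop}

\begin{proof}
We first realize the characters $\psi_O$ inside $H$. Let $\widetilde{V} = \bigoplus_{\beta \in \Delta} V_\beta$, with its $\Z_p$-structure. Let $C$ be the torus acting by scalars on the summands, and put $G_2 = \widetilde{G} \cdot C \subset \GL(\widetilde{V})$. Then $C$ is an induced torus, and $G_2/C = G^{\ad}$.

With $\nabla$, $\phi$ and the filtration by degree, $\widetilde{V} \otimes R'$ is a Fontaine--Laffaille module, and these three structures come from $G_2$. So each representation $T$ of $G_{2, \Q_p}$ gives a filtered $F$-isocrystal over $R'$. It is a direct summand of a sum of tensor constructions of $\widetilde{V} \otimes R'[p^{-1}]$. By Theorem \ref{thm:FL}(1), it therefore comes from a crystalline representation of $\pi_1(R'[p^{-1}])$. This defines a fiber functor on the representations of $G_{2, \Q_p}$, and the comparison isomorphism trivializes it on those of $G^{\ad}$. The extensions of this trivialization form a $C$-torsor, which is trivial by Hilbert's Theorem 90. We obtain
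\[
\rho_2\colon \pi_1(R'[p^{-1}]) \to G_2(\Q_p),
\]
which agrees with $\rho$ in $G^{\ad}$, and whose period matrix agrees with $y$ in $G^{\ad}$.

For representations of $G_2/\widetilde{G}$, the filtered $F$-isocrystal is pulled back from $\cO_K$. So $\rho_2$ maps the geometric fundamental group into $\widetilde{G}(\Q_p)$. On this group, its image in $G$ differs from $\rho$ by a homomorphism to the center of $G$, which has order prime to $p$. By Kummer theory, $\mathrm{Spec}(R_x \otimes_{\cO_K} \overline{K})$ has no nontrivial connected abelian cover of degree prime to $p$. So the homomorphism vanishes on $\Gal_{L_x\overline{K}}$. Since $\widetilde{G} \to G$ is finite, we conclude that $\rho_2(\Gal_{L_x\overline{K}}) \subset H$.

Over $L_x$, the subobject $N_O[p^{-1}]$ has slope and Hodge weight $0$. It corresponds to an unramified subrepresentation of $\widetilde{V}_{\Q_p}$, on which Galois acts by $\psi_O$. By Proposition \ref{prop:P}, this subrepresentation becomes over $K$ the sum of the $\widetilde{P}$-stable lines in the $V_\beta$ with $\beta \in O$. The group $\widetilde{P}(\Z_p)$ acts on it through the factor of $\mathbb{S}(\Z_p)$ indexed by $O$. As $\Gal_{L_x\overline{K}} \to \Gal_{\kappa_x}$ is surjective, the image of $H$ in $\mathbb{S}(\Z_p)$ contains the image of $(\psi_O)_{O \subset J}$.

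Apply Propositions \ref{prop:simple-zero} and \ref{prop:local} with $I = J$. The image of $H$ then contains the factor indexed by some orbit $O_1$. Applying them with $I = J \setminus O_1$, we see that it contains a second factor. Continuing in this way, we obtain all the factors.
\end{proof}

\section{The Galois image} \label{sec:image}

\subsection{The case of curves}

We keep the notation above, and write $\widetilde{P} = U \rtimes M$ for a Levi decomposition. Let $M'$ be the derived group of $M$. It is simply connected, and $M/M' = \mathbb{S}$. Gothic letters denote Lie algebras over $\F_p$.

We use the following form of \cite[Thm.~A]{Nori}. If $p$ is large compared with $n$, then the truncated logarithm and exponential give a bijection between subgroups of $\GL_n(\F_p)$ generated by elements of order $p$ and Lie subalgebras of $\mathfrak{gl}_n(\F_p)$ spanned by nilpotent elements.

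\begin{thm} \label{thm:curve}
We have $H = \widetilde{P}(\Z_p)$. In particular, $\rho(\Gal_{L\overline{K}})$ is the stabilizer of $P$ in the closure of $\Gamma$.
\end{thm}

\begin{proof}
Theorem \ref{thm:subspaces} applies as well to $P$-subquotients of a fixed representation.

\medskip
\textit{Step 1: the Levi factor modulo $p$.}
Let $B \subset \GL(\mathfrak{m}')$ be the image of $\Gal_L$. The logarithms of its elements of order $p$ span a $B$-stable subspace $\mathfrak{b} \subset \mathfrak{m}'$. By Theorem \ref{thm:subspaces}, $\mathfrak{b}$ is an ideal.

Suppose $\mathfrak{b}$ does not contain some simple ideal $\mathfrak{m}_1$. Then the image of $B$ in $\GL(\mathfrak{m}_1)$ has order prime to $p$. By Jordan's theorem, it has an abelian subgroup of index at most $c$. This subgroup has an eigenvector $v$ over an extension of $\F_p$ of degree at most $\dim \mathfrak{m}_1$. The orbit of the line of $v$ under $B \times \Gal(\overline{\F}_p/\F_p)$ has $d \leq c$ elements. Their product is a $B$-stable line in $\mathrm{Sym}^d\,\mathfrak{m}_1$, so it is $M$-stable by Theorem \ref{thm:subspaces}. By unique factorization and connectedness of $M$, the line of $v$ is $M$-stable. This is impossible in a semisimple Lie algebra. Hence $\mathfrak{b} = \mathfrak{m}'$.

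By Nori's theorem, $B$ contains the image of $M'(\F_p)$. The group $M'(\F_p)$ is perfect, and $\Gal(L\overline{K}/L)$ is prosolvable. So the image of $\Gal_{L\overline{K}}$ also contains the image of $M'(\F_p)$. Let $H'$ be the closed commutator subgroup of the image of $H$ in $M(\Z_p)$. Then $H' \subset M'(\Z_p)$ maps onto $M'(\F_p)$.

\medskip
\textit{Step 2: the Levi factor over $\Z_p$.}
We argue as in \cite[Ch.~IV, 3.4]{Serre}. Let $\xi \in \mathfrak{m}'$ be nilpotent, and let $h \in H'$ lift $\exp(\xi)$. Since $p$ is large, $h^p \equiv 1 + p\xi \pmod{p^2}$ in a faithful representation. The nilpotent elements span $\mathfrak{m}'$, so $H'$ maps onto $M'(\Z/p^2)$. Taking further $p$-th powers gives $H' = M'(\Z_p)$. By Proposition \ref{prop:torus}, $H$ maps onto $M(\Z_p)$.

\medskip
\textit{Step 3: the unipotent radical.}
Let $\nu$ be the sum of the coroots of the roots in $U$. It is a central cocharacter of $M$ defined over $\Z_p$, with weights in $[1, c]$ on $\mathfrak{u}$. Put $\tau = \nu([2])$, where $[2]$ is the Teichm\"uller lift. Since $p$ is large, $\tau$ centralizes no nontrivial element of $U(\F_p)$. By Step 2, $H$ contains an element of order prime to $p$ mapping to $\tau$. By the Schur--Zassenhaus theorem, we may change the Levi decomposition so that $\tau \in H$.

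Let $U'$ be the image of $H \cap U(\Z_p)$ in $U(\F_p)$. The group $\Gal_L$ acts on $\widetilde{P}$ by conjugation through the image of $P$ in $G^{\ad}$, and it preserves $H$. Write the image of an element of $\Gal_L$ as $um$, according to the Levi decomposition. Applying it to $\tau$ shows that $u\tau u^{-1}\tau^{-1} \in H \cap U(\Z_p)$. The map $u \mapsto u\tau u^{-1}\tau^{-1}$ is injective on $U(\F_p)$ and preserves the finite set $U'$. So the reduction of $u$ lies in $U'$.

By the Lazard correspondence, $\mathfrak{u}' = \log U'$ is a Lie subalgebra of $\mathfrak{u}$. It is $\Gal_L$-stable, hence $P$-stable by Theorem \ref{thm:subspaces}. So $\mathfrak{m} + \mathfrak{u}'$ is stable under $U'$ and under the Levi factor, and hence under $\Gal_L$. By Theorem \ref{thm:subspaces} again, it is an ideal of $\mathrm{Lie}(\widetilde{P})$. It therefore contains $[\mathfrak{m}, \mathfrak{u}] = \mathfrak{u}$, and $U' = U(\F_p)$. The kernel of $U(\Z_p) \to U(\F_p)$ consists of $p$-th powers, so it lies in the Frattini subgroup. Thus $U(\Z_p) \subset H$.

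This proves $H = \widetilde{P}(\Z_p)$. The last assertion follows, because the closure of $\Gamma$ lies in the image of $\widetilde{G}(\Z_p)$.
\end{proof}

\subsection{The general case} \label{sec:general}

We return to the notation of Section \ref{sec:intro}. For a group $\Pi_1$ normalizing $G$, write $(\Pi_1)_P$ for the stabilizer of $P$.

\begin{lem} \label{lem:normal}
Let $\Pi_1 \subset \Pi_2$ be subgroups of $\GL(V_p)$ normalizing $G$, such that $\Pi_1 \cap G(\Z_p)$ has finite index in $\Pi_1$ and contains the image of $\widetilde{P}(\Z_p)$. Let $H_2 \subset \Pi_2$ contain $(\Pi_1)_P$ as a normal subgroup, and suppose $H_2\Pi_1 = \Pi_2$. Then $H_2 = (\Pi_2)_P$.
\end{lem}

\begin{proof}
The Zariski closure of $(\Pi_1)_P$ has identity component $P_{\Q_p}$, so $H_2$ normalizes $P$. Hence $(\Pi_2)_P = H_2 (\Pi_1)_P = H_2$.
\end{proof}

\begin{thm} \label{thm:final}
For all but finitely many $v$, there is a parabolic subgroup $P \subset G$ of type $J$ such that $\rho(\Gal_L) = \Pi_P$ and $\rho(\Gal_{L\overline{F}_v}) = (\Pi^{\mathrm{geo}})_P$. These groups contain the image of $\widetilde{P}(\Z_p)$.
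\end{thm}

\begin{proof}
We may assume that $X$ is affine, of dimension $n + 1 \geq 1$. By the Bertini and Lefschetz theorems, a general linear projection $X \to \mathbf{A}^n$ has as geometric generic fiber a smooth connected curve $X_1$ whose fundamental group maps onto $\pi_1(X_{\overline{F}})$. Let $t_1, \ldots, t_n$ be the coordinates, and embed $F(t_1, \ldots, t_n)$ in $\C$. Let $X_2$ be the Galois cover of an open subset of $X_1$ given by Lemma \ref{lem:frame}. Let $A \supset \cO_F[t_1, \ldots, t_n]$ be a ring for which Theorem \ref{thm:curve} holds for $X_2$.

Let $k_v$ be the residue field of $v$, let $k$ be an algebraic closure of $k_v(t_1, \ldots, t_n)$, and put $K = W(k)[p^{-1}]$. Map $\cO_F[t_1, \ldots, t_n]$ to $W(k)$ by $t_j \mapsto [t_j]$. By generic smoothness and Hensel's lemma, this map extends to $A$ for almost all $v$. Let $L_1$ and $L_2$ be the completions of $K(X_1)$ and $K(X_2)$ at the generic points of the special fibers. The Hodge cocharacter is unchanged under $L \to L_1 \to L_2$. So Theorem \ref{thm:curve} gives $P$ of type $J$, and determines $\rho(\Gal_{L_2\overline{K}})$.

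The special fiber of $X_2$ is geometrically irreducible, so $\Gal_{L_1\overline{K}}$ maps onto the Galois group of the cover. By Lemma \ref{lem:normal},
\[
\rho(\Gal_{L_1\overline{K}}) = (\Pi^{\mathrm{geo}})_P.
\]
Let $L_0 \subset L$ be the closure of $F(t_1, \ldots, t_n)$. Then $\overline{L}_0$ is dense in $\overline{K}$, so $L\overline{L}_0$ is dense in $L_1\overline{K}$. Both fields are henselian. Hence $\Gal_{L_1\overline{K}}$ is identified with $\Gal_{L\overline{L}_0}$, which is a normal subgroup of $\Gal_L$. Finally, $\Gal_L$ maps onto $\Gal_{F_v}$, so $\rho(\Gal_L)\Pi^{\mathrm{geo}} = \Pi$. Applying Lemma \ref{lem:normal} with $\Pi_1 = \Pi^{\mathrm{geo}}$, and with $\Pi_2$ equal to $\Pi$ or $\Pi^{\mathrm{geo}}$, gives both equalities.
\end{proof}

\begin{rem} \label{rem:exceptions}
Any prime $p \geq 5$ is exceptional for some family of elliptic curves. Take a fine modular curve of level prime to $p$, and adjoin a $(p-1)$-th root of the Eisenstein series $E_{p-1}$. This cover is totally ramified at the zeros of $E_{p-1}$, so it does not change $\Pi^{\mathrm{geo}}$. Its reduction is the Igusa cover of level $p$, so it replaces $\rho(\Gal_{L\overline{F}_v})$ by a subgroup of index $p - 1$.
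\end{rem}

\subsection{Applications}

\begin{cor} \label{cor:igusa}
Under the hypotheses of Corollary \ref{cor:intro-igusa}, for almost all $v$ there is a $\Gal_L$-stable filtration $W_0 \subset W_1 \subset \cdots \subset W_i = V'$ such that $(W_j/W_{j-1})(j)$ is unramified and free of rank $h^j$. The map
\[
\Gal_{\overline{k}_v(X)} \longrightarrow \prod_{j < i/2} \GL\big((W_j/W_{j-1})(j)\big)
\]
is surjective.
\end{cor}

\begin{proof}
Frobenius acts on $\Delta$ trivially in the symplectic case, and through $\mathrm{O}(V')/\mathrm{SO}(V')$ in the orthogonal case. In the latter case it fixes the class of $\mu$, because the middle Hodge number is nonzero. So $J = J_\mu$, and $P$ is the stabilizer of a self-dual flag $(W_j)$ with graded ranks $h^j$. This flag is $\Gal_L$-stable.

The line $\det W_j$ is a highest weight line in an exterior power of $V'$. Over the field $L_2$ above, its $D_{\cris}$ is a $\nabla$-stable line in the corresponding irreducible representation. By Lemma \ref{lem:multiplicity}, it has the lowest Hodge weight occurring there, namely $\sum_{l \leq j} l h^l$. So $W_j/W_{j-1}$ has the single Hodge weight $j$. Being crystalline, it is the twist by $\Z_p(-j)$ of an unramified representation. Thus the $F$-crystal is generically ordinary, and these unramified representations correspond to its slope parts.

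The kernel of $\widetilde{P} \to \prod_{j < i/2} \GL(W_j/W_{j-1})$ is smooth and connected. In the orthogonal case, this uses that the middle Hodge number is at least $2$. By Lang's theorem, the map is surjective on $\Z_p$-points. Now apply Theorem \ref{thm:final}.
\end{proof}

\begin{cor} \label{cor:components}
Suppose $\Pi^{\mathrm{geo}} \subset G(\Z_p)$. For almost all $v$ and all $n \geq 1$, the components in Corollary \ref{cor:intro-components} are in $\Pi^{\mathrm{geo}}$-equivariant bijection with $(G/P)(\Z/p^n)$.
\end{cor}

\begin{proof}
Let $\Pi_n$ be the kernel of the action of $\Pi^{\mathrm{geo}}$ on $V_p/p^n$. The components correspond to the extensions to the cover of the valuation of $L\overline{F}_v$. By Theorem \ref{thm:final}, these form the set $\Pi^{\mathrm{geo}}/\Pi_n(\Pi^{\mathrm{geo}})_P$. By strong approximation \cite{Nori}, $\Pi^{\mathrm{geo}}$ contains the image of $\widetilde{G}(\Z_p)$ for large $p$. So it acts transitively on $(G/P)(\Z_p)$, and the orbits of $\Pi_n$ are the fibers of reduction modulo $p^n$.
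\end{proof}

\end{document}
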